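\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prb}{\mathbf{Pr}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ent}{\mathsf{ent}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Uniqueness of the Bulk State of the\\
Two-Dimensional Coulomb Gas for $\beta\le 2$}
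\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The two-dimensional Coulomb gas is expected to have a single fluid phase at
high temperature. At fixed inverse temperature $\beta$, however, its
microscopic limit has been identified only in the determinantal case
$\beta=2$. We prove that for every $0<\beta\le2$ the free energy of Lebl\'e
and Serfaty (2017) has exactly one minimizer. This point process is
isometry-invariant and mixing, and its structure factor is at most $1$. For
every regular confining potential, it is the local limit of the gas at all
but a vanishing fraction of bulk points. We also show that in the finite gas
the number of particles in a disc of radius $R$ has variance $O(R^{4/3})$.
The proof carries the curvature method of Chen and Wang (2026) for
ultra-log-concave distributions over to a long-range system. The local
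curvature of the gas is governed by the kernel $-|x-y|^\beta$, which is
conditionally positive semidefinite exactly when $\beta\le2$. A Bochner
formula and Poisson stochastic localization turn this into concentration at
the speed of the large deviation principle, which excludes a second phase.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem in statistical mechanics is to show that a particle system
has only one phase when the temperature is high. For summable interactions,
Dobrushin's criterion and the cluster expansion both do this by comparing
the temperature with the total interaction felt by one particle. For the
Coulomb gas in the plane, also called the one-component plasma, particles
repel through the potential $-\log|x-y|$. The total interaction is then
infinite at every temperature, and neither tool applies directly.

On the line, the same interaction is well understood, in large part because
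it is convex once the particles are ordered. The microscopic limit exists for
every inverse temperature $\beta$ \cite{VV09}, does not depend on the
confining potential \cite{BEY14}, and is the only minimizer of the free
energy \cite{EHL21}. In the plane, the logarithm is harmonic and this
convexity is lost. At $\beta=2$ the gas is determinantal and converges to the
Ginibre process \cite{Gin65,AHM11}. Simulations indicate a fluid up to
$\beta\approx140$ \cite{CLWH82}.

Lebl\'e and Serfaty \cite{LS17} gave the question a precise form. They showed
that the spatially averaged microscopic statistics concentrate on the
minimizers of a free energy $\F_\beta$, defined on stationary point
processes. Whether the minimizer is unique at high temperature was left open;
see \cite{Lew22,Ser24} for surveys. To our knowledge, uniqueness was not
known for any $\beta$, including $\beta=2$.

A different kind of convexity has meanwhile been developed for discrete
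distributions. Chen and Wang \cite{CW26} call a measure on $\mathbb N^d$
ultra-log-concave if a local curvature matrix, which records how inserting
one particle changes the rate of inserting another, is positive
semidefinite. They deduce dimension-free functional inequalities from this
condition. The condition concerns the sign of the interaction and places no
bound on its size.

We therefore ask: \emph{Can a sign condition on two-particle insertions
replace summability, and force the planar Coulomb gas to have a single
phase?} We show that it can, at every temperature from the Ginibre
temperature upward.

\subsection{Uniqueness and Universality}

The Coulomb gas with $N$ particles and potential $V$ is the probability
measure on $(\R^2)^N$ given by
\begin{equation}\label{eq:gas}
 \mu_{N}^{V}(\mathrm d\mathbf x)\ \propto\
 \prod_{i<j}|x_i-x_j|^\beta\,\prod_{i=1}^N e^{-\beta NV(x_i)/2}\dd x_i .
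\end{equation}
For a regular potential (Definition~\ref{def:regular}), the particles fill a
compact set $\Sigma$ with density $m_V=\Delta V/(4\pi)$. The configuration
seen from $x\in\Sigma$ at the microscopic scale is
\[
 \C_{N,x}:=\sum_{i=1}^N\delta_{\sqrt N(x_i-x)} .
\]
The free energy of a stationary point process $Q$ is
$\F_\beta(Q):=\frac\beta2\W(Q)+\ent(Q)$. Here $\W$ is the renormalized
Coulomb energy per unit area, and $\ent$ is the specific relative entropy
with respect to the Poisson process.

\begin{theorem}[Uniqueness; informal version of Theorems~\ref{thm:unique}
and~\ref{thm:mixing} and Corollary~\ref{cor:C1}]\label{thm:intro-unique}
For every $0<\beta\le2$, the free energy $\F_\beta$ has a unique minimizer
$P_\beta$. It is invariant under all isometries of the plane and is mixing.
The function $\beta\mapsto\min\F_\beta$ is continuously differentiable on
$(0,2)$.
\end{theorem}

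In this range there is thus no phase coexistence, no crystalline or
orientational order, and no first-order transition. The variational
principle only describes averages over the observation point $x$. We also
remove this average.

\begin{theorem}[Universality; informal version of
Theorem~\ref{thm:universal} and Corollary~\ref{cor:structure}]
\label{thm:intro-universal}
Let $0<\beta\le2$ and let $V$ be regular. For all $x\in\Sigma$ outside a set
of area $o(1)$, the law of $\C_{N,x}$ is within $o(1)$ of $P_\beta$ dilated
to intensity $m_V(x)$. The structure factor of $P_\beta$ is at most $1$.
\end{theorem}

\subsection{Functional Inequalities and Number Variance}

Both theorems rest on the fact that symmetric functions of the gas satisfy
the same tensorization inequalities as functions of independent points. Write
$\Var_i$ and $\Ent_i$ for variance and entropy in the $i$-th particle, given
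all the others.

\begin{theorem}[Informal version of Theorems~\ref{thm:poincare}
and~\ref{thm:entropy}]\label{thm:intro-fi}
For $0<\beta\le2$, any confining potential, and any symmetric function $F$
(positive in the second inequality),
\[
 \Var[F]\le\sum_{i=1}^N\E\big[\Var_i[F]\big],\qquad
 \Ent[F]\le\sum_{i=1}^N\E\big[\Ent_i[F]\big].
\]
\end{theorem}

No smoothness of $F$ is needed, so the inequalities apply to counting
statistics.

\begin{theorem}[Informal version of Theorem~\ref{thm:number}]
\label{thm:intro-number}
For $0<\beta\le2$ and quadratic $V$, the number of particles in a bulk disc
of microscopic radius $R$ has variance $O(R^{4/3})$, uniformly in $N$.
\end{theorem}

The best earlier bound that we know for the finite gas is due to Lebl\'e
\cite{Leb21}. It holds for all $\beta$ and improves on $R^2$ by a power of
$\log R$.

Three questions are not answered here. We prove nothing for $\beta>2$, where
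the curvature condition fails (Remark~\ref{rem:sharp}).
Theorem~\ref{thm:intro-universal} allows a small exceptional set of points.
Theorem~\ref{thm:intro-number} does not reach the conjectured order $R$.

\subsection{Our Approach}

\paragraph{Local curvature.}
Let $a(\eta)$ be the weight of a configuration $\eta$ in \eqref{eq:gas}. The
curvature matrix of \cite{CW26} then has entries
\[
 1-\frac{a(\eta)\,a(\eta+\delta_x+\delta_y)}
        {a(\eta+\delta_x)\,a(\eta+\delta_y)}=1-|x-y|^\beta .
\]
The potential and the field of all other particles cancel in this ratio, and
the long-range difficulty goes with them. Because the number of particles is
fixed, the matrix only has to be tested against signed measures of total mass
zero. On these it is nonnegative for $\beta\le2$, by a theorem of Schoenberg
\cite{Sch38}. A Bochner formula then gives the variance inequality.

\paragraph{Poisson stochastic localization.}
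A variance inequality alone bounds the probability of a deviation of order
$N$ by $e^{-c\sqrt N}$, and we need $e^{-cN}$. As in \cite{CW26}, we use that
the curvature is unchanged by tilting and by pinning. Revealing the particles
one at a time then upgrades the variance inequality to the entropy
inequality.

\paragraph{From concentration to uniqueness.}
By the large deviation lower bound of \cite{LS17}, the gas imitates any given
minimizer with probability $e^{-o(N)}$. By concentration, two different
behaviors cannot both be this likely. The same concentration shows that a
deformation of entropy cost $o(N)$ leaves the local statistics unchanged at
most points. A microscopic shift along an incompressible flow is such a
deformation, and this gives Theorem~\ref{thm:intro-universal}.

\subsection{Related Work}

\paragraph{Coulomb gases.}
For all $\beta$, local laws hold down to the microscopic scale and give
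subsequential local limits \cite{AS21}, and smooth linear statistics have
Gaussian fluctuations of order one \cite{LS18,BBNY19,Ser23}. Lebl\'e
\cite{Leb24} proved that local limits of the plasma are
translation-invariant, number-rigid, and satisfy DLR equations. These results
do not compare two limit points. Debye screening was established by
expansion methods for certain three-dimensional Coulomb systems in a
perturbative regime \cite{BF80,Imb83}.

\paragraph{Log-concave polynomials.}
Anari, Liu, Oveis Gharan, and Vinzant \cite{ALOV24} showed that determinantal
weights raised to a power in $[0,1]$ are strongly log-concave. This covers
the weights $\prod_{i<j}|x_i-x_j|^\beta$ on a finite subset of the plane. On
such a set, Theorem~\ref{thm:intro-fi} follows from their work and that of
Cryan, Guo, and Mousa \cite{CGM21}; see also \cite{AJKPV22}. We therefore do
not claim Theorem~\ref{thm:intro-fi} as new. We give a short direct proof in
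the continuum, along the route of \cite{CW26}. Our contribution is
Theorems~\ref{thm:intro-unique}, \ref{thm:intro-universal},
and~\ref{thm:intro-number}.

\paragraph{Bochner formulas and localization.}
Bochner formulas for particle systems go back to \cite{BCDP06}. Kondratiev,
Kuna, and Ohlerich \cite{KKO13} used one to prove a spectral gap at every
activity for integrable potentials $\phi$ with $1-e^{-\phi}$ positive
definite; see also \cite{GJMPPS26}. Entropy conservation along a localization
process is the framework of Chen and Eldan \cite{CE25}.

\paragraph{Concentration and uniqueness.}
For lattice systems with summable interactions, Gaussian concentration is
known to imply uniqueness of the translation-invariant Gibbs measure
\cite{CR22}. Section~\ref{sec:unique} uses the same principle. In
Section~\ref{sec:universal} we bound the cost of a deformation together with
that of its inverse, a device from proofs of the Mermin--Wagner theorem
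\cite{FP81}.

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation and states the large deviation
principle. Sections~\ref{sec:bochner} and~\ref{sec:localization} prove the
variance and entropy inequalities. Section~\ref{sec:unique} proves
uniqueness, Section~\ref{sec:universal} proves universality, and
Section~\ref{sec:number} treats the number variance.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Unless stated otherwise, $0<\beta\le2$. We write
$\Ent[F]:=\E[F\log F]-\E[F]\log\E[F]$, and $\KL$ for relative entropy. The
disc with center $z$ and radius $r$ is $B(z,r)$, and $|A|$ is the area of a
set $A$.

Let $\X$ be the space of locally finite counting measures on $\R^2$ with the
vague topology. For $\C\in\X$, we write $\ip{\varphi}{\C}:=\int\varphi\dd\C$,
and $\C+z$ for the translate of $\C$ by $z$. A point process is a probability
measure $Q$ on $\X$, and $Q(f):=\int f\dd Q$. We let $Q^{(m)}$ be the image
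of $Q$ under the dilation by $m^{-1/2}$, which multiplies the intensity by
$m$.

A \emph{test observable of radius $r$} is a function
\[
 f(\C)=e^{-\ip{\varphi}{\C}},\qquad
 \varphi\in C^1(\R^2),\quad \varphi\ge0,\quad
 \operatorname{supp}\varphi\subseteq B(0,r).
\]
It is continuous on $\X$ and takes values in $(0,1]$. A suitable countable
family of test observables determines both the law of a point process and
weak convergence to it \cite{Kal17}.

\subsection{Tilts and Pinnings}

\begin{definition}
A \emph{reference measure} is a nonzero finite measure $w$ on $\R^2$ with a
density and with finite moments of all orders. The $N$-particle gas with
reference measure $w$ is
\[
 \mu_{N,w}(\mathrm d\mathbf x)\ \propto\
 \prod_{i<j}|x_i-x_j|^\beta\prod_{i=1}^N w(\mathrm dx_i).
\]
\end{definition}

Two closure properties can be read off from the density.
\begin{itemize}
\item \textbf{Tilting.} If $0<\inf\theta\le\sup\theta<\infty$, then
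reweighting $\mu_{N,w}$ by $\prod_i\theta(x_i)$ gives $\mu_{N,\theta w}$.
\item \textbf{Pinning.} Given $x_1,\dots,x_k$, the other particles have law
$\mu_{N-k,w'}$, where
$w'(\mathrm dx)=\prod_{j\le k}|x-x_j|^\beta\,w(\mathrm dx)$ is again a
reference measure.
\end{itemize}

\subsection{Large Deviations for Empirical Fields}

The equilibrium measure of $V$ is the probability measure $\sigma$ that
minimizes $-\iint\log|x-y|\dd\sigma\dd\sigma+\int V\dd\sigma$. We denote its
support by $\Sigma$.

\begin{definition}\label{def:regular}
A potential $V\in C^\infty(\R^2)$ is \emph{regular} if
$V(x)/\log|x|\to\infty$ as $|x|\to\infty$, the set $\Sigma$ is the closure of
a connected open set with $C^1$ boundary, $\Delta V>0$ on $\Sigma$, and
$V-2\int\log|\cdot-y|\dd\sigma(y)$ attains its minimum only on $\Sigma$.
\end{definition}

For regular $V$, the measure $\sigma$ has density $m_V=\Delta V/(4\pi)$ on
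$\Sigma$. Under $\mu_N^V$, the empirical measure $N^{-1}\sum_i\delta_{x_i}$
converges weakly in probability to $\sigma$ \cite{CGZ14}. The potential
$V_0(x):=\pi|x|^2$ is regular; for it, $\Sigma$ is the centered disc of area
$1$ and $m_{V_0}=1$.

The \emph{tagged empirical field} is the random probability measure on
$\Sigma\times\X$ given by
\[
 \bar P_N:=\frac1{|\Sigma|}\int_\Sigma\delta_{(x,\,\C_{N,x})}\dd x .
\]
We take $\W$ and $\ent$ as defined in \cite{LS17}, with background density
and Poisson intensity equal to $1$. We use them only through the following
statement. It combines the main theorem of \cite{LS17} with the basic
properties and scaling relations of the two functionals given there.

\begin{theorem}[Lebl\'e--Serfaty \cite{LS17}]\label{thm:LS}
Let $\beta>0$ and let $V$ be regular.
\begin{enumerate}
\item On stationary point processes, $\W$ and $\ent$ are affine, lower
semicontinuous, and bounded below. The sublevel sets of $\ent$ are compact.
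The minimum of $\F_\beta$ is finite and attained, and every minimizer has
intensity $1$.
\item Under $\mu_N^V$, the field $\bar P_N$ satisfies a large deviation
principle in the weak topology, at speed $N$, with a good rate function
$I_V$. Every zero of $I_V$ has the form
$|\Sigma|^{-1}\int_\Sigma\delta_x\otimes Q_x^{(m_V(x))}\dd x$, where $Q_x$
minimizes $\F_\beta$ for almost every $x$.
\item If $V=V_0$, then $I_V(\mathrm dx\otimes Q)=\F_\beta(Q)-\min\F_\beta$
for every stationary $Q$.
\end{enumerate}
\end{theorem}

\section{Bakry--\'Emery Theory for Coulomb Gases}\label{sec:bochner}

This section proves the variance inequality for $\mu=\mu_{N,w}$. We first
determine the sign of the curvature and then insert it into a Bochner
formula.

\subsection{Two-Particle Curvature}

\begin{lemma}[Schoenberg \cite{Sch38}]\label{lem:schoenberg}
Let $\eta$ be a finite signed measure on $\R^2$ with $\eta(\R^2)=0$ and
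$\int|x|^2\dd|\eta|<\infty$. Then
$\iint|x-y|^\beta\,\eta(\mathrm dx)\,\eta(\mathrm dy)\le0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:schoenberg}]
For $\beta=2$, the integral equals $-2|\int x\dd\eta|^2$. For $\beta<2$,
there is $c_\beta>0$ such that
\[
 |x-y|^\beta=c_\beta\int_0^\infty\big(1-e^{-s|x-y|^2}\big)s^{-1-\beta/2}\dd s .
\]
Integrate against $\eta\otimes\eta$ and apply Fubini's theorem. For each $s$,
the constant $1$ contributes zero, and the Gaussian kernel is positive
semidefinite.
\end{proof}

\begin{lemma}\label{lem:two}
If $(x_1,x_2)\sim\mu_{2,w}$ and $u$ is bounded with $\E[u(x_1)]=0$, then
$\E[u(x_1)u(x_2)]\le0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Let $K(a,b):=\iint|x-y|^\beta a(x)b(y)\,w(\mathrm dx)\,w(\mathrm dy)$. The
hypothesis says that $K(u,1)=0$. Choose $t\in\R$ with $\int(u-t)\dd w=0$. By
Lemma~\ref{lem:schoenberg},
\[
 0\ge K(u-t,u-t)=K(u,u)+t^2K(1,1)\ge K(u,u).
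\]
Finally, $\E[u(x_1)u(x_2)]=K(u,u)/K(1,1)$.
\end{proof}

\subsection{Bochner Formula and Poincar\'e Inequality}

Let $\E_i$ be conditional expectation given all particles except $x_i$, and
$\E_{ij}$ conditional expectation given all except $x_i$ and $x_j$. The
operators $D_i:=I-\E_i$ are orthogonal projections on $L^2(\mu)$. The
generator $\Lc:=-\sum_iD_i$ removes each particle at rate $1$ and reinserts
it according to its conditional law. Its Dirichlet form is
\[
 -\E[F\,\Lc F]=\sum_i\E\big[(D_iF)^2\big]=\sum_i\E\big[\Var_i[F]\big].
\]

\begin{theorem}[Bochner Formula]\label{thm:bochner}
For $F\in L^2(\mu)$ and $i\ne j$, set
\[
 u_{ij}:=\E_jF-\E_{ij}F,\qquad h_{ij}:=F-\E_iF-\E_jF+\E_{ij}F .
\]
Then
\[
 \E\big[(\Lc F)^2\big]
 =-\E[F\,\Lc F]+\sum_{i\ne j}\E\big[h_{ij}^2\big]
  -\sum_{i\ne j}\E[u_{ij}u_{ji}].
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:bochner}]
Expand $(\sum_iD_iF)^2$. The diagonal terms give the Dirichlet form. For
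$i\ne j$, we have $D_iF=h_{ij}+u_{ij}$ and $D_jF=h_{ij}+u_{ji}$. Since
$u_{ij}$ does not depend on $x_j$, it is orthogonal to $D_jF$. Hence
$\E[h_{ij}u_{ij}]=-\E[u_{ij}u_{ji}]$, and likewise
$\E[h_{ij}u_{ji}]=-\E[u_{ij}u_{ji}]$. It follows that
$\E[D_iF\,D_jF]=\E[h_{ij}^2]-\E[u_{ij}u_{ji}]$.
\end{proof}

\begin{theorem}[Poincar\'e Inequality]\label{thm:poincare}
Every symmetric $F\in L^2(\mu_{N,w})$ satisfies
$\Var[F]\le\sum_i\E[\Var_i[F]]$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Let $F$ be bounded and symmetric, and condition on all particles except $x_i$
and $x_j$. This pair is a two-particle gas. By the symmetry of $F$, there is
one bounded function $u$, of conditional mean zero, with $u_{ij}=u(x_i)$ and
$u_{ji}=u(x_j)$. Lemma~\ref{lem:two} gives $\E[u_{ij}u_{ji}]\le0$, so
Theorem~\ref{thm:bochner} gives $\E[(\Lc F)^2]\ge-\E[F\Lc F]$.

The operator $-\Lc$ is bounded, self-adjoint, and nonnegative, and it
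preserves the subspace of symmetric functions. By density, $\Lc^2\succeq-\Lc$
on that subspace. The spectrum of $-\Lc$ there is therefore contained in
$\{0\}\cup[1,\infty)$. If $\Lc F=0$, then $F=\E_iF$ for every $i$. As $\mu$
and $w^{\otimes N}$ have the same null sets, $F$ is then constant. The claim
follows from the spectral theorem.
\end{proof}

\begin{corollary}[Spectral Independence]\label{cor:SI}
For every bounded measurable $\varphi$,
\[
 \Var\Big[\sum_i\varphi(x_i)\Big]\le N\,\Var[\varphi(x_1)]
 \le\E\Big[\sum_i\varphi(x_i)^2\Big].
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:SI}]
For $F=\sum_j\varphi(x_j)$, we have
$\E[\Var_i[F]]=\E[\Var_i[\varphi(x_i)]]\le\Var[\varphi(x_i)]$.
\end{proof}

\begin{remark}\label{rem:sharp}
The first inequality of Corollary~\ref{cor:SI} fails for every $\beta>2$.
Take $N=2$, let $w$ approach the uniform measure on the corners of a square,
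and let $\varphi=\pm1$ alternate around the corners. Then
$\E[\varphi(x_1)\varphi(x_2)]$ tends to
$(2^{\beta/2}-2)/(2^{\beta/2}+2)>0$.
\end{remark}

\section{Poisson Stochastic Localization}\label{sec:localization}

Give the particles independent uniform labels in $[0,1]$, and at time $t$
reveal those with label at most $t$. The conditional laws of the hidden
particles form the Poisson stochastic localization of \cite{CW26}. Since $N$
is fixed, these laws change only when a particle is revealed. After $k$
arrivals, the law is the pinning of $\mu_{N,w}$ at the $k$ revealed points.
By exchangeability, we may simply reveal $x_1,x_2,\dots$ in order. We bound
the entropy lost at one arrival and then multiply the bounds.

\subsection{Entropic Stability}

\begin{lemma}\label{lem:generating}
If $0<\inf\theta\le\sup\theta<\infty$, then
$\E[\prod_i\theta(x_i)]\le\E[\theta(x_1)]^N$ under $\mu_{N,w}$.
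\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:generating}]
For $t\in[0,1]$, set $\theta_t:=1+t(\theta-1)$ and
$\varphi_t:=(\theta-1)/\theta_t$. Let
$\Lambda(t):=\log\E[\prod_i\theta_t(x_i)]$, and let a superscript $t$ refer
to the tilted gas $\mu_{N,\theta_tw}$. Then
$\Lambda'=N\,\E^t[\varphi_t(x_1)]$. Since
$\partial_t\varphi_t=-\varphi_t^2$, Corollary~\ref{cor:SI} for the tilted gas
gives
\[
 \Lambda''=\Var^t\Big[\sum_i\varphi_t(x_i)\Big]-N\,\E^t[\varphi_t(x_1)^2]
 \le-N\,\E^t[\varphi_t(x_1)]^2=-\frac{(\Lambda')^2}{N}.
\]
Thus $e^{\Lambda/N}$ is concave, and
$e^{\Lambda(1)/N}\le1+\Lambda'(0)/N=\E[\theta(x_1)]$.
\end{proof}

\begin{lemma}\label{lem:stability}
If $F$ is symmetric and $0<\inf F\le\sup F<\infty$, then
$N\,\Ent\big[\E[F\mid x_1]\big]\le\Ent[F]$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:stability}]
Normalize $\E[F]=1$ and write $\theta(x_1):=\E[F\mid x_1]$. The Gibbs
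variational principle gives
\[
 \Ent[F]\ge\E\Big[F\sum_i\log\theta(x_i)\Big]
           -\log\E\Big[\prod_i\theta(x_i)\Big].
\]
By symmetry, the first term equals $N\,\Ent[\theta(x_1)]$. The logarithm is
at most $0$ by Lemma~\ref{lem:generating}.
\end{proof}

\subsection{Entropy Factorization and Concentration}

\begin{theorem}[Entropy Factorization]\label{thm:entropy}
If $F$ is symmetric and $0<\inf F\le\sup F<\infty$, then
$\Ent[F]\le\sum_i\E[\Ent_i[F]]$ under $\mu_{N,w}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Let $e_k:=\E\big[\Ent[F\mid x_1,\dots,x_k]\big]$. Apply
Lemma~\ref{lem:stability} to the pinned gas of $N-k$ particles and take
expectations. By the chain rule for entropy, this gives
$(N-k)(e_k-e_{k+1})\le e_k$. Therefore
\[
 e_{N-1}\ge e_0\prod_{k=0}^{N-2}\frac{N-k-1}{N-k}=\frac{e_0}{N}.
\]
Here $e_0=\Ent[F]$, and $Ne_{N-1}=\sum_i\E[\Ent_i[F]]$ by symmetry.
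\end{proof}

\begin{corollary}\label{cor:conc}
Let $\mu=\mu_{N,w}$. Let $S$ be bounded and symmetric, and suppose that
moving one particle changes $S$ by at most $b$. Then, for all $t\ge0$ and all
probability measures $\nu$ on $(\R^2)^N$,
\[
 \Prb_\mu\big[|S-\E_\mu[S]|\ge t\big]\le2e^{-2t^2/(Nb^2)},\qquad
 \big|\E_\nu[S]-\E_\mu[S]\big|\le b\sqrt{N\,\KL(\nu\|\mu)/2}.
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:conc}]
Suppose that $Y$ takes values in an interval of length $b$, and let
$\Lambda_Y$ be its log moment-generating function. Then
$\Lambda_Y''\le b^2/4$, so
\[
 \frac{\Ent[e^{\lambda Y}]}{\E[e^{\lambda Y}]}
 =\lambda\Lambda_Y'(\lambda)-\Lambda_Y(\lambda)
 =\int_0^\lambda s\,\Lambda_Y''(s)\dd s\le\frac{\lambda^2b^2}{8}.
\]
Use this for each $\Ent_i[e^{\lambda S}]$ in Theorem~\ref{thm:entropy}. We
obtain $\lambda\Lambda_S'-\Lambda_S\le N\lambda^2b^2/8$. Integrating the
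derivative of $\Lambda_S(\lambda)/\lambda$ gives
$\Lambda_S(\lambda)\le\lambda\E_\mu[S]+N\lambda^2b^2/8$ for all real
$\lambda$. The first claim follows from Markov's inequality. The second
follows from $\lambda\E_\nu[S]\le\KL(\nu\|\mu)+\Lambda_S(\lambda)$. In both
cases we optimize over $\lambda$.
\end{proof}

\section{Uniqueness of the Bulk State}\label{sec:unique}

We now compare Corollary~\ref{cor:conc} with Theorem~\ref{thm:LS}. For a test
observable $f$ of radius $r$ and a measurable $g:\Sigma\to[-1,1]$, define
\begin{equation}\label{eq:S}
 S_g:=N\int_\Sigma g(x)\,f(\C_{N,x})\dd x .
\end{equation}
Moving one particle affects $f(\C_{N,x})$ only if $x$ is within $r/\sqrt N$
of its old or new position, and then by at most $1$. Hence
Corollary~\ref{cor:conc} applies to $S_g$ with $b=2\pi r^2$, for every $N$
and every $g$.

\subsection{Minimizers of the Free Energy}

\begin{theorem}\label{thm:unique}
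For $0<\beta\le2$, the functional $\F_\beta$ has exactly one minimizer
$P_\beta$. For every stationary $Q$ and every test observable $f$ of radius
$r$,
\[
 |Q(f)-P_\beta(f)|^2\le2\pi^2r^4\,\big(\F_\beta(Q)-\F_\beta(P_\beta)\big).
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Take $V=V_0$ and $g=1$, so that $S_1/N=\int f(\C)\dd\bar P_N(x,\C)$. Let
$a_N:=\E[S_1]/N$. Fix a stationary $Q$ for which
$\gamma:=\F_\beta(Q)-\min\F_\beta$ is finite, and fix $\varepsilon>0$. The
set of $\bar P$ with $|\int f\dd\bar P-Q(f)|<\varepsilon$ is an open
neighborhood of $\mathrm dx\otimes Q$. The large deviation lower bound and
Corollary~\ref{cor:conc} give
\[
 e^{-\gamma N-o(N)}\le\Prb\big[|S_1/N-Q(f)|<\varepsilon\big]
 \le2\exp\Big(-\frac{2N}{b^2}\big(|a_N-Q(f)|-\varepsilon\big)_+^2\Big).
\]
Let $N\to\infty$ and then $\varepsilon\to0$. This yields
\begin{equation}\label{eq:aN}
 \limsup_{N\to\infty}|a_N-Q(f)|\le b\sqrt{\gamma/2}.
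\end{equation}
If $Q$ is a minimizer, then $\gamma=0$ and $Q(f)=\lim_Na_N$. The sequence
$a_N$ does not depend on $Q$. So all minimizers agree on every test
observable, and they coincide. Substituting $\lim_Na_N=P_\beta(f)$ and
$b=2\pi r^2$ into \eqref{eq:aN} proves the inequality.
\end{proof}

\begin{remark}
The formula $P_\beta(f)=\lim_Na_N$ identifies $P_2$ as the Ginibre process of
intensity $1$. That process is thus characterized by its variational
principle.
\end{remark}

\subsection{Symmetry and Mixing}

\begin{theorem}\label{thm:mixing}
The process $P_\beta$ is invariant under all isometries. It is mixing: for
all $h,h'\in L^2(P_\beta)$, the covariance of $h(\C+z)$ and $h'(\C)$ tends to
$0$ as $|z|\to\infty$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
For $V=V_0$, both the gas and $\Sigma$ are invariant under the orthogonal
group. Composing $f$ with an orthogonal map therefore does not change $a_N$.
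Hence $P_\beta$ is invariant under orthogonal maps, and it is stationary by
definition.

Suppose that a translation-invariant event had probability strictly between
$0$ and $1$. Conditioning on it and on its complement would write $P_\beta$
as a mixture of two distinct stationary processes. Since $\F_\beta$ is
affine, both would be minimizers. So $P_\beta$ is ergodic.

Mixing now follows by a classical argument for the Euclidean group. Let
$U_zh(\C):=h(\C+z)$, acting on the complex Hilbert space $L^2_0$ of mean-zero
functions. By Fourier expansion in the rotation angle, $L^2_0$ is the closed
span of functions $h$ that are multiplied by $e^{ij\alpha}$ under the
rotation by $\alpha$, for some $j\in\mathbb Z$. For such $h$, the function
$z\mapsto\ip{U_zh}{h}$ is continuous, positive definite, and radial. Its
spectral measure $\tau$ is therefore rotation-invariant, and $\tau(\{0\})=0$
by ergodicity. With $J_0$ the Bessel function, dominated convergence gives
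\[
 \ip{U_zh}{h}=\int J_0(|k|\,|z|)\,\tau(\mathrm dk)\longrightarrow0
 \qquad\text{as }|z|\to\infty .
\]
It follows that $\ip{U_zh}{h'}\to0$ for every $h'$ in the closed span of the
translates of $h$. For $h'$ orthogonal to that span, the inner product is
zero. Thus $U_zh\to0$ weakly. This extends to all $h\in L^2_0$ by linearity
and density.
\end{proof}

\subsection{Dependence on the Temperature}

\begin{corollary}\label{cor:C1}
The maps $\beta\mapsto P_\beta$ and $\beta\mapsto\W(P_\beta)$ are continuous
on $(0,2]$. The function $p(\beta):=\min\F_\beta$ is continuously
differentiable on $(0,2)$, with $p'(\beta)=\W(P_\beta)/2$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:C1}]
The function $p$ is finite and concave on $(0,\infty)$, hence continuous. Let
$\beta_n\to\beta$ in $(0,2]$. Since $\W$ is bounded below, the numbers
$\ent(P_{\beta_n})$ are bounded, so the sequence $P_{\beta_n}$ is relatively
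compact. By lower semicontinuity, each limit point $Q$ has
$\F_\beta(Q)\le p(\beta)$. Hence $P_{\beta_n}\to P_\beta$. Moreover,
\[
 \limsup_n\frac{\beta_n}{2}\W(P_{\beta_n})
 =p(\beta)-\liminf_n\ent(P_{\beta_n})\le\frac\beta2\W(P_\beta).
\]
With the lower semicontinuity of $\W$, this gives
$\W(P_{\beta_n})\to\W(P_\beta)$. Finally, $\W(P_\beta)/2$ is a supergradient
of $p$ at $\beta$. A concave function with a continuous choice of
supergradients is continuously differentiable.
\end{proof}

\section{Universality of Local Statistics}\label{sec:universal}

Throughout this section, $V$ is regular and $\mu=\mu_N^V$. Write
$P_x:=P_\beta^{(m_V(x))}$. By Theorems~\ref{thm:LS} and~\ref{thm:unique}, the
good rate function $I_V$ has a single zero, and $\bar P_N$ converges to it in
probability. So, for every bounded continuous $G$ on $\Sigma\times\X$,
\begin{equation}\label{eq:averaged}
 \int_\Sigma\E\big[G(x,\C_{N,x})\big]\dd x\longrightarrow
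 \int_\Sigma P_x\big(G(x,\cdot)\big)\dd x .
\end{equation}
This still allows the law of $\C_{N,x}$ to oscillate in $x$ at the
microscopic scale. We exclude that by showing that microscopic shifts cost
little entropy.

\subsection{Entropy Cost of a Microscopic Shift}

Let $\chi$ be smooth with compact support in the interior of $\Sigma$. Set
$\psi:=m_V^{-1}\nabla^\perp\chi$, extended by zero. Then
$\operatorname{div}(m_V\psi)=0$, so the flow $\Phi_t$ of $\psi$ preserves the
equilibrium measure $\sigma$. Let $\nu_t$ be the law of
$(\Phi_tx_1,\dots,\Phi_tx_N)$ under $\mu$.

\begin{lemma}\label{lem:shift}
For every fixed $s\in\R$, we have $\KL(\nu_{s/\sqrt N}\,\|\,\mu)=o(N)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
Let $v_t(x):=V(\Phi_tx)-V(x)$. For $x\ne y$, define
\[
 k_t(x,y):=-\log\frac{|\Phi_tx-\Phi_ty|}{|x-y|}+\frac{v_t(x)+v_t(y)}2 .
\]
A change of variables gives
\begin{equation}\label{eq:KL}
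 \KL(\nu_t\|\mu)=\frac\beta2\,\E\Big[\sum_{i\ne j}k_t(x_i,x_j)\Big]
 +\E\Big[\sum_i\Big(\frac\beta2v_t(x_i)-\log\det D\Phi_t(x_i)\Big)\Big].
\end{equation}
The second expectation is $O(N|t|)$.

Regard $d(t):=\Phi_tx-\Phi_ty$ as a complex number. Its $j$-th derivative is
$\psi_j(\Phi_tx)-\psi_j(\Phi_ty)$, where $\psi_1:=\psi$ and
$\psi_{j+1}:=(\psi\cdot\nabla)\psi_j$. These fields are Lipschitz, so the
ratios $d^{(j)}/d$ are bounded. The derivatives of $\log|d|$ are real parts
of polynomials in these ratios. Hence the first three $t$-derivatives of
$k_t$ are bounded, uniformly in $t$ and in $x\ne y$. Since $k_0=0$,
\[
 k_t+k_{-t}=t^2\kappa+O(|t|^3),
\]
where $\kappa:=\partial_t^2k_t|_{t=0}$ is bounded and is continuous off the
diagonal.

Because $\Phi_t$ preserves $\sigma$, we have $\iint k_t\dd\sigma\dd\sigma=0$
for all $t$, and so $\iint\kappa\dd\sigma\dd\sigma=0$. The empirical measure
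converges to $\sigma$ in probability, and $\sigma\otimes\sigma$ gives no mass
to the diagonal. Therefore $\E[\sum_{i\ne j}\kappa(x_i,x_j)]=o(N^2)$. Adding
\eqref{eq:KL} for $t$ and for $-t$ gives
\[
 \KL(\nu_t\|\mu)+\KL(\nu_{-t}\|\mu)=t^2\,o(N^2)+O(N^2|t|^3)+O(N|t|).
\]
Both terms on the left are nonnegative, and the right side is $o(N)$ when
$t=s/\sqrt N$.
\end{proof}

\subsection{Convergence without Averaging}

\begin{theorem}\label{thm:universal}
Let $0<\beta\le2$ and let $V$ be regular. For every test observable $f$,
\[
 \int_\Sigma\big|\E[f(\C_{N,x})]-P_x(f)\big|\dd x\longrightarrow0 .
\]
Consequently, the law of $\C_{N,x}$ converges weakly to $P_x$ in Lebesgue
measure on $\Sigma$: every sequence of values of $N$ has a subsequence along
which the convergence holds for almost every $x$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Write $f=e^{-\ip{\varphi}{\cdot}}$ and $q_N(x):=\E_\mu[f(\C_{N,x})]$. Fix $s$
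and let $t:=s/\sqrt N$. Apply the second inequality of
Corollary~\ref{cor:conc} to the observable \eqref{eq:S}, with $\nu=\nu_t$ and
with $g(x)$ the sign of $\E_{\nu_t}[f(\C_{N,x})]-q_N(x)$. By
Lemma~\ref{lem:shift},
\begin{equation}\label{eq:shift1}
 \int_\Sigma\big|\E_{\nu_t}[f(\C_{N,x})]-q_N(x)\big|\dd x
 \le b\sqrt{\frac{\KL(\nu_t\|\mu)}{2N}}\longrightarrow0 .
\end{equation}

Next we compare $\varphi(\sqrt N(\Phi_tx_i-x))$ with
$\varphi(\sqrt N(x_i-x)+s\psi(x))$. Both vanish unless
$|x_i-x|=O(N^{-1/2})$. In that case
$\sqrt N(\Phi_tx_i-x_i)=s\psi(x)+O(N^{-1/2})$, so the two values differ by
$O(N^{-1/2})$. The absolute difference therefore has integral $O(N^{-3/2})$
over $x$. Sum over the $N$ particles, and use that $e^{-y}$ is $1$-Lipschitz
for $y\ge0$. Then \eqref{eq:shift1} becomes
\begin{equation}\label{eq:shift2}
 \int_\Sigma\big|\E_\mu[f(\C_{N,x}+s\psi(x))]-q_N(x)\big|\dd x
 \longrightarrow0 .
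\end{equation}

For $L>0$, let $A_L(x,\C):=L^{-1}\int_0^Lf(\C+s\psi(x))\dd s$. The function
$G(x,\C):=|A_L(x,\C)-P_x(f)|$ is continuous and bounded by $1$. Average
\eqref{eq:shift2} over $s\in[0,L]$ by dominated convergence, and then apply
\eqref{eq:averaged}. We obtain
\[
 \limsup_N\int_\Sigma|q_N(x)-P_x(f)|\dd x
 \le\lim_N\int_\Sigma\E\big[G(x,\C_{N,x})\big]\dd x
 =\int_\Sigma P_x\big(|A_L(x,\cdot)-P_x(f)|\big)\dd x .
\]
Each $P_x$ is stationary and mixing by Theorem~\ref{thm:mixing}. So the last
integrand tends to $0$ as $L\to\infty$ whenever $\psi(x)\ne0$. The left side
is thus at most the area of $\{x\in\Sigma:\psi(x)=0\}$. This area can be made
arbitrarily small by taking $\chi$ equal to the first coordinate on a large
compact subset of the interior of $\Sigma$. This proves the first claim.

For the second claim, apply the first to a countable convergence-determining
family of test observables, and extract a diagonal subsequence.
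\end{proof}

\begin{corollary}\label{cor:structure}
For every $\varphi\in C_c(\R^2)$,
\[
 \Var_{P_\beta}\big[\ip{\varphi}{\C}\big]\le\int\varphi^2\dd x .
\]
Equivalently, the spectral measure of $P_\beta$ has a density, the structure
factor, and this density is at most that of the Poisson process.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:structure}]
Take $V=V_0$. By Theorem~\ref{thm:universal}, there are a point $x$ and a
subsequence along which $\C_{N,x}$ converges in law to $P_\beta$. Along it,
$M_N:=\ip{\varphi^2}{\C_{N,x}}$ is tight, and
$\Var[M_N]\le\|\varphi\|_\infty^2\,\E[M_N]$ by Corollary~\ref{cor:SI}. By
Chebyshev's inequality, tightness forces $\E[M_N]$ to be bounded. So $M_N$ is
bounded in $L^2$. Since $P_\beta$ has intensity $1$, it follows that
$\E[M_N]\to\int\varphi^2$. Corollary~\ref{cor:SI} also gives
$\Var[\ip{\varphi}{\C_{N,x}}]\le\E[M_N]$, and variance is lower
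semicontinuous under convergence in law.
\end{proof}

\section{Number Variance}\label{sec:number}

In this section, $V=V_0$ and $\C_N:=\C_{N,0}$. Fix $\delta\in(0,1)$, and call
$B(0,(1-\delta)\sqrt{N/\pi})$ the \emph{bulk}. We split the indicator of a
disc into a rough part near its boundary and a smooth remainder.
Corollary~\ref{cor:SI} controls the rough part, and the following known
estimates control the remainder.

\begin{theorem}[Armstrong--Serfaty \cite{AS21}; Serfaty \cite{Ser23}]
\label{thm:smooth}
For every $\beta>0$ there are $\ell_*$ and $K$, depending only on $\beta$ and
$\delta$, such that the following holds for all large $N$. If $B$ is a disc
of radius $\ell\ge\ell_*$ contained in the bulk, then
$\E[\C_N(B)]\le K\ell^2$. If, in addition, $\xi$ is smooth, is supported in
$B$, and has $\|\nabla^k\xi\|_\infty\le\ell^{-k}$ for $0\le k\le4$, then
$\Var[\ip{\xi}{\C_N}]\le K$.
\end{theorem}

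\begin{theorem}\label{thm:number}
For $0<\beta\le2$ there are $R_*$ and $K'$, depending only on $\beta$ and
$\delta$, such that the following holds for all large $N$. If $R\ge R_*$ and
$B(z,2R)$ is contained in the bulk, then
\[
 \Var\big[\C_N(B(z,R))\big]\le K'R^{4/3}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:number}]
Let $D:=B(z,R)$ and $\ell_j:=2^jR^{1/3}$. Let $J$ be the largest index with
$\ell_J\le R/10$, and take $R_*$ so large that $J\ge0$ and $\ell_0\ge\ell_*$.
Fix a smooth probability density supported in the unit disc. Let $\varphi_j$
be the convolution of $\mathbf 1_D$ with this density rescaled to radius
$\ell_j$. Then
\[
 \mathbf 1_D=(\mathbf 1_D-\varphi_0)
 +\sum_{j=0}^{J-1}(\varphi_j-\varphi_{j+1})+\varphi_J .
\]

The first term is bounded by $1$ in absolute value, and its support is
covered by $O(R/\ell_0)$ bulk discs of radius $\ell_0$. By
Corollary~\ref{cor:SI} and Theorem~\ref{thm:smooth}, its linear statistic has
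variance $O(R\ell_0)=O(R^{4/3})$.

The function $\varphi_j-\varphi_{j+1}$ is supported within $2\ell_j$ of
$\partial D$, and its $k$-th derivatives are $O(\ell_j^{-k})$. A smooth
partition of unity at scale $\ell_j$ splits it into $O(R/\ell_j)$ pieces.
Each piece is a bounded multiple of a function $\xi$ as in
Theorem~\ref{thm:smooth}. By the triangle inequality in $L^2$, the linear
statistic of $\varphi_j-\varphi_{j+1}$ has standard deviation $O(R/\ell_j)$.
In the same way, $\varphi_J$ splits into $O(1)$ pieces, since $\ell_J>R/20$.

Adding the standard deviations gives
$O(R^{2/3})+\sum_{j\le J}O(R/\ell_j)=O(R^{2/3})$.
\end{proof}

\section*{AI Disclosure}

This paper, including its proofs, was written by an AI system.
Theorems~\ref{thm:LS} and~\ref{thm:smooth} are results from the literature,
restated in our normalization and not reproved. These restatements and most
of the bibliography were written from memory.

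\end{document}
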